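\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}
\title[Stable bundles of rank $n$ with $k$ sections]{Stable bundles of rank $n$ with $k$ sections\\ on a general curve of large genus}
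\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H60, 14H51}
\keywords{Algebraic curves, stable bundles, Brill-Noether loci, Petri map, homogeneous varieties}

\begin{abstract}
For any $k>n\ge1$ and all sufficiently large $g$, we determine the degrees in which a general curve of genus $g$ carries a stable, or a semistable, bundle of rank $n$ with $k$ independent sections. Such bundles exist when the Brill-Noether number is non-negative. When it is negative, they exist only if $n$ and $k$ have a common factor, $g$ satisfies a congruence and the degree lies in a short explicit interval. The main step shows that a map to a Grassmannian of nearly minimal degree is either reducible or governed by one of the Hermitian symmetric spaces in Satake's list.
\end{abstract}
\maketitle

\section{Introduction}
The starting point of this paper is a theorem of Grzegorczyk, Mercat and Newstead \cite{GMN}: a general curve of genus $10$ has a stable bundle of rank $2$ and degree $d$ with $4$ sections exactly when the expected dimension of the family of such bundles is non-negative, although this fails on certain Petri curves. They treated this as the first open case of the non-emptiness problem of higher rank Brill-Noether theory. We solve that problem on the general curve for every rank and every larger number of sections, in all but finitely many genera.

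Let $C$ be a smooth complex projective curve of genus $g$. We write $B(n,d,k)$ (resp.\ $\widetilde B(n,d,k)$) for the locus of stable (resp.\ semistable) bundles $E$ of rank $n$ and degree $d$ with $h^0(E)\ge k$. The {\em Brill-Noether number} is
\begin{equation}\label{beta}
\begin{split}
\beta(n,d,k)&=n^2(g-1)+1-k(k-d+n(g-1))\\
&=kd-n(k-n)(g-1)-k^2+1.
\end{split}
\end{equation}
For $n=1$ and $C$ general, its sign decides non-emptiness \cite{ACGH}. In higher rank it does not.

The case $k\le n$ is treated in \cite{BGN} and the case $k=n+1$ in \cite{BBN}. For $(n,k)=(2,4)$, the work of \cite{GMN} was continued by Farkas and Ortega \cite{FO} and by Bakker and Farkas \cite{BaF}; see also \cite{R}. For arbitrary $(n,k)$ there are existence theorems of Teixidor i Bigas \cite{T1} and Mercat \cite{Me}, and many examples with $\beta<0$ (see \cite{BN} and the survey \cite{GT}). We know of no published criterion, even a conjectural one, which accounts for these examples on the general curve.

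To state ours, let $k>n$ and put
$$m=\gcd(n,k),\qquad n_0=n/m,\qquad k_0=k/m.$$
We call $g$ {\em exceptional} for $(n,k)$ if $k_0$ divides $n_0^2(g-1)+1$. By \eqref{beta}, this says that there is an integer $d_0$ with $\beta(n_0,d_0,k_0)=0$.

\medskip
\noindent{\bf Theorem \ref{main}.} {\em Fix $k>n\ge1$. There exists $g_0$ such that the following hold on a general curve of any genus $g\ge g_0$, for all $d$.
\begin{itemize}
\item[(i)] $B(n,d,k)\ne\emptyset$ if and only if either $\beta(n,d,k)\ge0$, or $g$ is exceptional and $d>md_0$.
\item[(ii)] $\widetilde B(n,d,k)\ne\emptyset$ if and only if either $\beta(n,d,k)\ge0$, or $g$ is exceptional and $d\ge md_0$.
\end{itemize}}
\medskip

In particular the sign of $\beta$ is the correct criterion for stable bundles whenever $k\ge m^2$, and so always in rank $2$ (Corollary \ref{cor2}). For fixed $n$ and $\varepsilon>0$, a single $g_0$ serves for all $k>n$ and all slopes up to $(1-\varepsilon)g$ (Corollary \ref{corunif}). The proof gives no value for $g_0$, and slopes close to $g-1$ remain open (Remark \ref{limits}).

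In section \ref{generic}, we show that a semistable bundle of bounded rank on a very general curve has nearly the cohomology predicted by Riemann-Roch. Section \ref{weights} sets up a calculus for slopes taken modulo $o(g)$. In section \ref{lie}, we use it to attach a Lie algebra to a map of nearly minimal degree from $C$ to a Grassmannian, and we list the homogeneous varieties which arise. Section \ref{petri} proves a Petri theorem for maps to these varieties; this turns the asymptotic information into exact inequalities. Non-existence follows in section \ref{empty} and existence in section \ref{exist}. The main theorem and some examples are in section \ref{final}.

Several of the tools are borrowed. The estimate in Proposition \ref{small} is of a kind familiar from limit multiplicities \cite{DW}. The use of first order deformations of $C$ to study the Petri map is due to Arbarello and Cornalba \cite{AC}. Lemma \ref{strict} imitates the strictness of morphisms of mixed Hodge structures, and the count of jets in section \ref{petri} follows Bogomolov-McQuillan \cite{BM} and Bost \cite{Bo}. The construction in Proposition \ref{excep} is Mercat's \cite{Me}.

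Throughout, $K$ and $T_C$ are the canonical and tangent bundles of $C$, and $\mu_{\max}$, $\mu_{\min}$ are the extreme Harder-Narasimhan slopes. We use freely that tensor products and symmetric powers of semistable bundles are semistable. For a non-constant map $f:C\to Y$, we regard $T_C$ as a subsheaf of $f^*T_Y$.

\section{Bundles and maps on a generic curve}\label{generic}
A curve is {\em generic} if its moduli point lies in no proper closed subset of $\mathcal M_g$ defined over $\Qb$. Non-emptiness of $B(n,d,k)$ or $\widetilde B(n,d,k)$ is a constructible condition defined over $\mathbb Q$, so it is enough to study generic curves.

We work with {\em sequences} of generic curves with $g\to\infty$, carrying sheaves of bounded rank, and we suppress the index. The symbols $O(\ )$ and $o(\ )$ refer to the sequence, constants such as $\varepsilon$ and $c$ are positive and independent of $g$, and assertions are meant for all large $g$. To prove such an assertion, it suffices to prove it along a subsequence of any given subsequence. We may therefore assume that all ranks are constant and pass to further subsequences as needed.

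For a coherent sheaf $G$, let $G^+\subset G$ be the inverse image of the part of the Harder-Narasimhan filtration of $G/\text{torsion}$ with slopes $>g-1$.

\begin{proposition}\label{small}
There is a function $\eta(g)=o(g)$ such that $h^0(G)\le\eta(g)\rk G$ for every semistable bundle $G$ of slope $\le g-1$ on a generic curve of genus $g$.
\end{proposition}
\begin{proof}
By properness of the relative moduli spaces of semistable bundles, it suffices to find one curve of each genus with this property. For every $g\ge2$ there is a closed hyperbolic surface of genus $g$ whose injectivity radius $R$ tends to infinity with $g$; one can even take $R$ of order $\log g$ \cite{LP,KS}. Take this surface for $C$.

We may assume $G$ stable. Give it the projectively flat Hermitian metric of constant curvature \cite{NS}. Pull back to the unit disc so that a given point $p$ lifts to $0$. A section $s$ becomes a holomorphic vector function $u$, with $|s|^2=|u|^2(1-|z|^2)^w$ and $w=\mu(G)/(g-1)\le1$. The area form is $4(1-|z|^2)^{-2}$ times Lebesgue measure, and the disc $|z|<\rho:=\tanh(R/2)$ embeds in $C$. Since $|u|^2$ is subharmonic,
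$$\|s\|_{L^2}^2\ge4\pi|s(p)|^2\int_0^{\rho^2}(1-t)^{w-2}dt\ge4\pi|s(p)|^2\log\cosh^2(R/2).$$
Evaluation at $p$ has rank at most $\rk G$. So an orthonormal basis of $H^0(G)$ satisfies $\sum|s_i(p)|^2\le\rk G/(4\pi\log\cosh^2(R/2))$. Integration over $C$, of area $4\pi(g-1)$, gives the result with $\eta(g)=(g-1)/\log\cosh^2(R/2)$.
\end{proof}

\begin{corollary}\label{RR}
\begin{itemize}
\item[(i)] Both $h^0(G/G^+)$ and $h^1(G^+)$ are at most $\eta(g)\rk G$. Hence $h^0(G)=\chi(G^+)+o(g)$.
\item[(ii)] A bundle $G$ with $\mu_{\min}(G)\ge(1+\varepsilon)g$ is generically generated.
\end{itemize}
\end{corollary}
\begin{proof}
(i) follows from Proposition \ref{small} and Serre duality. For (ii), suppose that all sections lie in a proper subbundle $G'$. Since $\chi(G/G'^+)\ge\varepsilon g$, we obtain the contradiction
$$\chi(G)\le h^0(G')=\chi(G'^+)+o(g)\le\chi(G)-\varepsilon g+o(g).\qedhere$$
\end{proof}

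Let $f:C\to Y$ be a map to a variety defined over an algebraically closed field $\mathbb F\subset\CC$ of transcendence degree $t$. We can {\em spread out} $f$: there are a smooth irreducible $\mathbb F$-variety $Z$, a family of smooth curves $\pi:\cC\to Z$ and a map $F:\cC\to Y$, whose fibre at a point $z_0\in Z(\CC)$ generic over $\mathbb F$ is $f$. The image of $Z$ in $\mathcal M_g$ has dimension at least $3g-3-t$. By generic smoothness, the Kodaira-Spencer map at $z_0$ has at least this rank.

\begin{lemma}\label{key}
Let $Y^\circ\subset Y$ be a smooth locally closed subvariety of a fixed smooth projective variety, both defined over $\mathbb F$. Let $f:C\to Y$ be non-constant and send all but finitely many points to $Y^\circ$. Let $T^\circ\subset f^*T_Y$ be the subbundle which is generically $f^*T_{Y^\circ}$.
\begin{itemize}
\item[(i)] The map $H^1(T_C)\to H^1(T^\circ)$ has rank at most $t$. In particular, $h^0(T^\circ/T_C)\ge3g-3-t$.
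\item[(ii)] If $t=0$, every homomorphism from $T^\circ$ to a bundle $Q$ with $\mu_{\max}(Q)\le(1-\varepsilon)g$ vanishes on $T_C$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) A dense open subset of $\cC$ maps to $Y^\circ$, so $T_C\to T^\circ$ factors through $T_{\cC}|_C$. The image of the Kodaira-Spencer map dies in $H^1(T_\cC|_C)$.

(ii) By (i) and duality, $H^0(Q^*\otimes K)\to H^0(K^2)$ is zero. But $Q^*\otimes K$ is generically generated by Corollary \ref{RR}(ii).
\end{proof}

\section{Weights and balanced maps}\label{weights}
A bundle is {\em pure of weight} $w$ if all its Harder-Narasimhan slopes are $wg+o(g)$. A {\em mixed} bundle is a bundle $A$ with an increasing filtration by subbundles $W_wA$, jumping at a fixed finite set of rational numbers, such that $\gr_wA$ is pure of weight $w$. Sums, duals and tensor products of mixed bundles are mixed. A {\em morphism} of mixed bundles is a homomorphism preserving $W$.

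For any filtered bundle put $\wt A=\sum w\rk\gr_wA$. A subbundle $S$ and a quotient bundle $Q$ of a mixed bundle inherit filtrations (saturated, in the case of $Q$). Comparing graded pieces gives
\begin{equation}\label{ineq}
\deg S\le g\wt S+o(g),\qquad \deg Q\ge g\wt Q-o(g).
\end{equation}
We call $S$ {\em tight} if $\deg S=g\wt S+o(g)$. The comparison is then an equality up to $o(g)$ on each graded piece, so $S$ and $A/S$ are mixed. Images and sums of subbundles are understood to be saturated when we call them tight.

\begin{lemma}\label{strict}
The kernel and image of a morphism $u:A\to B$ of mixed bundles are tight, and $u$ is strictly compatible with $W$ at the generic point. Consequently sums, intersections, images and inverse images of tight subbundles are tight.
\end{lemma}
\begin{proof}
Let $I$ be the image sheaf and $\bar I$ its saturation. Let $a$ and $b$ be their weights for the filtrations induced by $A$ and $B$ respectively. Since $u$ preserves $W$, we have $a\ge b$, with equality only if the filtrations agree generically. By \eqref{ineq},
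$$ga-o(g)\le\deg I\le\deg\bar I\le gb+o(g).$$
So $a=b$ and $\bar I$ is tight. The kernel is tight by additivity of degree and weight. The remaining operations are kernels or images of morphisms.
\end{proof}

Fix a vector space $V$ of dimension $k$, put $x=n/k$, and let $X$ be the Grassmannian of $n$-dimensional quotients of $V$. A map $f:C\to X$ is an exact sequence
$$0\longrightarrow M\longrightarrow V\otimes\cO\longrightarrow E\longrightarrow0.$$
We have $f^*T_X=\Hom(M,E)$ and, if $d=\deg E$,
\begin{equation}\label{chi}
\mu(f^*T_X)=\frac{\mu(E)}{1-x},\qquad\chi(f^*T_X)=\beta(n,d,k)+k^2-1.
\end{equation}
We say that $f$ is {\em balanced} if $E$ is pure of weight $1-x$ and $M$ is pure of weight $-x$.

\begin{proposition}\label{bal}
Let $E$ have rank $n$ and $\mu_{\max}(E)\le(1-x)g+o(g)$, and let $V\subset H^0(E)$. Then the subsheaf $E'$ generated by $V$ has rank $n$ and defines a balanced map.
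\end{proposition}
\begin{proof}
Put $x'=\rk E'/k$ and $M=\ker(V\otimes\cO\to E')$. Let $M_1$ be the first step of the Harder-Narasimhan filtration of $M$. Since $H^0(M)=0$, the map to a Grassmannian defined by $M_1\subset V\otimes\cO$ is not constant. The tangent bundle pulls back to $\Hom(M_1,V\otimes\cO/M_1)$, whose maximal slope is at most $\mu_{\max}(E')-\mu_{\max}(M)$. By Lemma \ref{key}(ii),
\begin{align*}
g-o(g)&\le\mu_{\max}(E')-\mu_{\max}(M)\le\mu_{\max}(E')+\frac{x'}{1-x'}\,\mu(E')\\
&\le\frac{\mu_{\max}(E')}{1-x'}\le\frac{1-x}{1-x'}\,g+o(g).
\end{align*}
As $x'\le x$, we get $x'=x$, and each inequality is an equality up to $o(g)$.
\end{proof}

\section{The Lie algebra of a balanced map}\label{lie}
Let $f$ be balanced. Then $V\otimes\cO$ is mixed, and so is every {\em tensor bundle}, that is, every finite sum of bundles $V^{\otimes a}\otimes V^{*\otimes b}\otimes\cO$. The bundle $\End V\otimes\cO$ has weights $-1,0,1$. Its subbundle $W_0$ is the stabiliser of $M$, and $\gr_1=f^*T_X$. A {\em grading element} at $p\in C$ is an endomorphism of $V$ acting by $-x$ on $M_p$ and by $1-x$ on $E_p$; it is semisimple and traceless. We denote a constant subspace and the corresponding trivial subbundle by the same letter, and write $\nabla$ for the trivial connection.

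\begin{proposition}\label{alg}
After passing to a subsequence, there is a tight Lie subalgebra $\fa\subset\End V$ with the following properties, which hold also along every further subsequence.
\begin{itemize}
\item[(i)] Generically, $T_C\subset\gr_1\fa$.
\item[(ii)] The bundle $\fh=W_0\fa$ preserves every tight subbundle of every tensor bundle, and its general fibre contains a grading element.
\item[(iii)] Every tight subbundle of $f^*T_X$ containing $T_C$ contains $\gr_1\fa$.
\item[(iv)] $\fa$ commutes with every element of $\End V$ which preserves $M$.
\end{itemize}
\end{proposition}
\begin{proof}
Consider finite families of tight subbundles $S_i\subset A_i$ of tensor bundles, which include $M\subset V\otimes\cO$. Let $\fh$ be the kernel of the morphism
\begin{equation}\label{act}
\End V\otimes\cO\longrightarrow\Theta:=\bigoplus\Hom(S_i,A_i/S_i).
\end{equation}
Choose the subsequence and the family so that $\rk\fh$ is minimal. Then enlarging the family does not change $\fh$, so $\fh$ preserves all tight subbundles. By Lemma \ref{strict}, $\fh$ is tight and $\gr\fh$ is generically the stabiliser of the graded subspaces $\gr S_i$. This stabiliser contains the grading operator, so $\fh$ generically contains a grading element.

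The family defines a map $\sigma$ from $C$ to a product $Y$ of Grassmannians, with $\sigma^*T_Y=\Theta$. Let $Y^\circ$ be the locus where each $S_i$ meets the filtration determined by $M$ in the same dimensions as at the general point of $C$. It is defined over $\mathbb Q$. It is a homogeneous bundle over $X$ whose fibre is a product of orbits of parabolic subgroups of the groups $GL(A_i)$. Hence it is smooth, and $T^\circ$ is the saturated sum of $W_0\Theta$ and the image $I$ of \eqref{act}. So $T^\circ$ is mixed with weights $\le1$, and $T^\circ/\bar I$ is mixed with weights $\le0$.

We may assume that the Harder-Narasimhan slopes of $T^\circ$, divided by $g$, converge. Let $P\subset T^\circ$ be the part for which the limits are $\ge1$. By Lemma \ref{key}(ii), $P$ contains $T_C$. By \eqref{ineq}, $P$ is tight and pure of weight $1$. Its map to $T^\circ/\bar I$ is zero by comparison of slopes. Thus there is a rational $1$-form $\alpha$ with values in $\End V$ such that $\nabla-\alpha$ preserves all the $S_i$, and the class of $\alpha$ modulo $\fh$ lies in a tight subbundle of pure weight $1$. This class is unique, so it too is unchanged when the family is enlarged.

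Passing to a subsequence again, choose a tight subbundle $\fa\subset\End V\otimes\cO$ of minimal rank containing $\fh$ and the values of $\alpha$. By Lemma \ref{strict}, it lies in every other such subbundle. In particular $\fa/\fh$ is pure of weight $1$, and so $W_0\fa=\fh$.

Since $\fa$ is tight, $[\fh,\fa]\subset\fa$. The bracket therefore induces a map $\bigwedge^2(\fa/\fh)\to(\End V\otimes\cO)/\fa$. It goes from weight $2$ to weights $\le1$, so it vanishes, and $\fa$ is a bundle of Lie algebras. Now add $\fa$ to the family. Both $\nabla-\alpha$ and $\alpha$ preserve $\fa$, so $\nabla$ does, and $\fa$ is constant. This proves (i) and (ii).

For (iii), the inverse image of the given subbundle in $\End V\otimes\cO$ is tight and contains $\fh$ and $\alpha$. For (iv), let $e$ preserve $M$. The constant line spanned by $(e,1)$ in $\End V\oplus\CC$ has weight $0$, so it is tight. Adding it to the family shows that $\fh$ and $\alpha$ commute with $e$. The centraliser of $e$ is tight by Lemma \ref{strict}, so it contains $\fa$.
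\end{proof}

A subspace $V_1\subset V$ has weight $n_1-x\dim V_1$, where $n_1$ is the rank of its image in $E$. So it is tight exactly when $n_1=x\dim V_1$. We call $f$ {\em irreducible} if this happens only for $V_1=0$ and $V_1=V$.

A bundle $T$, pure of weight $1$, is {\em uniformly stable} if there is a constant $c>0$ such that
\begin{equation}\label{us}
\chi(\Lambda)\le-cg\quad\text{for all subsheaves $\Lambda\subset T$ with $0<\rk\Lambda<\rk T$.}
\end{equation}
Equivalently, along no subsequence does $T$ have a non-zero proper tight subbundle.

\begin{proposition}\label{list}
Let $f$ be balanced and irreducible. After passing to a subsequence and translating by elements of $GL(V)$, the curve $f(C)$ lies in a fixed closed orbit $Y\subset X$ of a simple group $S$ acting on $V$ as in the following table.
\begin{center}\small
\begin{tabular}{cllll}
&$S$&$V$&$Y$&$\dim S/\dim Y$\\ \hline
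{\rm(a)}&$SL_k$&standard&$X$&$(k^2-1)/(n(k-n))$\\
{\rm(b)}&$SL_\ell$&$\bigwedge^p\CC^\ell$, $2\le p\le\ell-2$&$\PP^{\ell-1}$&$\ell+1$\\
{\rm(c)}&$Sp_{2n}$, $n\ge2$&standard&$LG(n,2n)$&$4-2/(n+1)$\\
{\rm(d)}&$SO_{2n}$, $n\ge4$&standard&$OG^+(n,2n)$&$4+2/(n-1)$\\
{\rm(e)}&$Spin_{q+2}$, $q\ge5$&(half-)spin&quadric $Q^q$&$(q+1)(q+2)/(2q)$
\end{tabular}
\end{center}
In {\rm(b)}, $x(1-x)=p(\ell-p)/\ell^2$, and in {\rm(c)--(e)}, $x=\frac12$. The bundle $f^*T_Y$ has the same slope as $f^*T_X$ and is uniformly stable.
\end{proposition}
\begin{proof}
We first show that $\fa$ acts irreducibly. By Lemma \ref{strict}, the unital associative algebra $A$ generated by $\fa$ is tight. So is its radical $J$, which is the kernel of the trace form, and so is $JV$. As $JV\ne V$, we get $J=0$.

The commutant $\mathfrak c$ of $\fa$ is also tight. By Proposition \ref{alg}(i), there is a rational form $\alpha$ with values in $\fa$ such that $\nabla-\alpha$ preserves $M$, and hence $W$. This connection acts on $\mathfrak c$ as $\nabla$. So each $W_w\mathfrak c$ is constant, and $\mathfrak c$ has only the weight $0$. Its elements therefore preserve $M$. Any element of $\End V$ preserving $M$ has tight eigenspaces, so it is a scalar. Thus $A$ is semisimple with scalar commutant, and $V$ is irreducible.

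It follows that $\fs=[\fa,\fa]$ is semisimple and $\fa\subset\fs\oplus\CC$. Take a general point $p$ and a grading element $h\in\fs$ at $p$. It grades $\fs=\fs_{-1}\oplus\fs_0\oplus\fs_1$, and the stabiliser of $M_p$ is the parabolic subalgebra $\fs_{-1}\oplus\fs_0$. So the orbit $Y$ of $f(p)$ is closed. Integrating $\nabla-\alpha$ near $p$ shows that $f(C)\subset Y$.

The representation $V$ is a tensor product of representations of the simple factors of $\fs$. Since $h$ has only two eigenvalues, it lies in one factor. Any other factor fixes $Y$ pointwise, so it preserves $M$ and consists of scalars, which is impossible. Hence $\fs$ is simple. The simple Lie algebras with an irreducible representation on which some semisimple element has exactly two eigenvalues were classified by Satake (\cite{Sa}, \cite[1.3.9]{De}). They are those of the table.

The variety $Y$ has Picard number $1$, and the first Chern class of a homogeneous bundle is proportional to the trace of $h$ on its fibre. Since $h$ acts by $1$ on both $T_Y$ and $T_X$, the slopes agree. Finally, $\fs_0$ acts irreducibly on $\fs_1$. By Proposition \ref{alg}(ii), $f^*T_Y=\gr_1\fa$ has no non-zero proper tight subbundle along any subsequence.
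\end{proof}

We call a balanced map {\em full} if $f^*T_X$ is uniformly stable.

\begin{lemma}\label{full}
If $f$ is full, every tight Lie subalgebra $\mathfrak b\subset\End V$ with $\gr_1\mathfrak b\ne0$ contains $\fsl(V)$.
\end{lemma}
\begin{proof}
By uniform stability, $\gr_1\mathfrak b$ has rank $\dim X$. Since $\wt\mathfrak b=0$, so does $\gr_{-1}\mathfrak b$. Thus, at a general $y\in f(C)$, the algebra $\mathfrak b$ spans $T_yX$ and contains $\Hom(E_y,M_y)$. It then contains $\Hom(E_{y'},M_{y'})$ for all $y'\in X$ near $y$, and these spaces span $\fsl(V)$.
\end{proof}

\section{A Petri theorem}\label{petri}
\begin{theorem}\label{pet}
Let $Y$ be a fixed projective homogeneous variety of positive dimension under a simple group $S$. Let $f:C\to Y$ be such that $T=f^*T_Y$ is pure of weight $1$ and uniformly stable. Then $H^1(T)=0$ and $\chi(T)\ge\dim S$.
\end{theorem}
\begin{proof}
The variety $Y$ is defined over $\Qb$. By Lemma \ref{key}(i) and duality, every homomorphism $\varphi:T\to K$ vanishes on $T_C$. This settles the case $Y=\PP^1$, so let $\dim Y\ge2$. Put $\cO_Y(1)=\det T_Y$, and take $c<\frac12$ in \eqref{us}.

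\smallskip
{\em Step 1. For fixed $D$, no non-zero $q\in H^0(\cO_Y(D))$ vanishes on $f(C)$.} Otherwise, after differentiating by elements of the Lie algebra of $S$, we may assume that $q$ has multiplicity exactly $1$ along $f(C)$. Apply Lemma \ref{key}(i) to the smooth locus of $\{q=0\}$, for which $t=O(1)$. Let $\Lambda\subset T^\circ$ be the inverse image of $(T^\circ/T_C)^+$. By Corollary \ref{RR} and \eqref{us},
$$3g-O(1)\le h^0(T^\circ/T_C)=\chi(\Lambda)+3g+o(g)\le(3-c)g+o(g),$$
a contradiction.

In particular no non-zero element of the Lie algebra vanishes along $f(C)$, so $h^0(T)\ge\dim S$. It remains to show that a non-zero $\varphi:T\to K$ would contradict Step 1.

\smallskip
{\em Step 2. A foliation.} Let $\mathbf P$ be the variety of lines in the cotangent spaces of $Y$, and $\theta:T_{\mathbf P}\to\cO_{\mathbf P}(1)$ its contact form. Then $\varphi$ defines a lift $\tilde f:C\to\mathbf P$, tangent to $\ker\theta$, with $\tilde f^*\cO_{\mathbf P}(1)\subset K$. Spread it out over $\Qb$ to $\widetilde F:\cC\to\mathbf P$. The form $\widetilde F^*\theta$ vanishes on the fibres of $\pi$. After shrinking $Z$, it therefore defines a map of constant rank
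$$\lambda:T_Z\longrightarrow\pi_*\widetilde F^*\cO_{\mathbf P}(1)$$
to a bundle of rank at most $g$.

Let $\tau$ be the saturation of $T_C$ in $\tilde f^*\ker\theta$, and put $\cN=\tau^\perp/\tau$, the orthogonal being taken for the Levi form of $\theta$. This form induces $\omega:\bigwedge^2\cN\to K$. Let $v,v'$ be local sections of $\ker\lambda$ near $z_0$. The bracket of a local lift of $v$ with a vertical vector field on $\cC$ is vertical, so it is killed by $\widetilde F^*\theta$. Hence the normal field of $v$ along $\tilde f$ is a section of $\cN$. By the definition of the Levi form, $\lambda([v,v'])=\omega(v,v')$ at $z_0$. Note that $\omega$ vanishes on $\cN^+$, since $\mu_{\min}(\cN^+\otimes\cN^+)>2g-2$.

Put $\iota=\lceil\eta(g)\dim\mathbf P\rceil=o(g)$. By Corollary \ref{RR}(i),
\begin{equation}\label{kill}
\parbox{0.8\textwidth}{if $\rk G\le\dim\mathbf P$, a section of $G$ which vanishes at $\iota$ general points lies in $G^+$.}\end{equation}
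For $s\ge\iota$, let $Z_s$ be the $s$-fold fibre product of $\cC$ over $Z$. Let $\mathcal H_s\subset T_{Z_s}$ consist of the vectors killed both by $\lambda$ and by the differential of the evaluation $Z_s\to\mathbf P^s$. Choose $p_1,p_2,\ldots\in C$ so that each $z_s=(z_0,p_1,\dots,p_s)$ is generic over $\Qb$.

At $z_s$, the distribution $\mathcal H_s$ projects isomorphically onto the space $H_s\subset\ker\lambda$ of vectors whose normal fields vanish at $p_1,\dots,p_s$. By \eqref{kill} these fields lie in $\cN^+$, so $\omega$ vanishes on $H_s$. As $z_s$ is generic, $\mathcal H_s$ is involutive on a Zariski neighbourhood of $z_s$. The codimension of $H_s$ in $T_{z_0}Z$ is at most $g+s\dim\mathbf P$. For $s=o(g)$, its image in $H^1(T_C)$ therefore has dimension at least $2g-o(g)$.

\smallskip
{\em Step 3. Positivity along a leaf.} Let $\cC_s$ be the family of curves over the germ of the analytic leaf through $z_s$, and $F_s:\cC_s\to Y$ the induced map. Put
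$$A_s=T_{\cC_s}|_C,\qquad\Lambda_s=dF_s(A_s)\subset T,\qquad N_s=\Lambda_s/T_C.$$
Then $\varphi(\Lambda_s)=0$, and $N_s$ is generated by $H_s$. The rank of $\Lambda_s$ does not increase with $s$, so we can choose $\iota\le s\le\iota\dim Y$ with $\rk\Lambda_s=\rk\Lambda_{s+\iota}$. Call this rank $r$; we have $r<\dim Y$. By genericity of $z_s$, the map $F_s$ has constant rank $r$ near a general point of $C$.

By \eqref{kill}, $N_{s+\iota}\subset N_s^+$, and so $N_s^+=N_s$. Since $h^0(N_s)\ge2g-o(g)$, Corollary \ref{RR}(i) gives
\begin{equation}\label{lam}
\chi(\Lambda_s)=\chi(N_s)-3(g-1)\ge-g-o(g).
\end{equation}

Suppose that $r=1$. Then all curves of the family $\cC_s$ map onto $\Gamma=f(C)$. If $\Gamma$ is rational, then $C\to\Gamma$ has degree at least $g/2$, so $\Gamma$ has bounded degree; this contradicts Step 1. Otherwise $C\to\Gamma$ is birational, because a generic curve is not a multiple cover of a curve of positive genus. The family then has constant moduli, contrary to Step 2. So $r\ge2$.

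Now \eqref{lam} gives $\mu(\Lambda_s)\ge g/2-o(g)$. By \eqref{lam} and \eqref{us}, every non-zero proper quotient bundle of $\Lambda_s$ has $\chi\ge(c-1)g-o(g)$, and hence slope at least $cg-o(g)$. Thus $\mu_{\min}(\Lambda_s)\ge cg/2$.

\smallskip
{\em Step 4. Counting jets.} Let $U=H^0(\cO_Y(D))$. Let $U_j\subset U\otimes\cO_C$ be the kernel of the map taking a section to the $(j-1)$-jet on $\cC_s$ of its pull-back. Then $U_j/U_{j+1}$ embeds in $S^jA_s^*\otimes f^*\cO_Y(D)$. Because $F_s$ has constant rank near a general point of $C$, the image lies generically, and hence everywhere, in the subbundle $S^j\Lambda_s^*\otimes f^*\cO_Y(D)$.

Write $\rho_j=\rk U_j/U_{j+1}$ and $a=\dim Y+1$, so that $\deg f^*\cO_Y(1)\le ag$. Each quotient $U_0/U_J$ has non-negative degree, so Step 3 gives
$$\sum_j\rho_j\,(aD-cj/2)\ge0.$$
Put $J_0=\lceil4aD/c\rceil$. The terms with $j>J_0$ are at most $-aD\rho_j$ and the others are at most $aD\rho_j$. Hence
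$$\sum_j\rho_j\le2\sum_{j\le J_0}\rho_j\le2\binom{J_0+r}{r}.$$
The right hand side is $O(D^r)$, uniformly in $g$, whereas $\dim U$ grows like $D^{\dim Y}$. For a suitable fixed $D$, we therefore have $\bigcap U_j\ne0$. A non-zero element of $U$ then vanishes to infinite order at a point of $C$, and so on all of $f(C)$. This contradicts Step 1.
\end{proof}

\section{Non-existence}\label{empty}
Define
$$\mu_1=(1-x)(g-1)+\frac1x,\qquad
\mu_*=\begin{cases}\mu_1-\frac1{n_0k_0}=\frac{d_0}{n_0}&\text{if $g$ is exceptional,}\\ \mu_1&\text{otherwise.}\end{cases}$$
These numbers depend only on $x$ and $g$. By \eqref{beta},
\begin{equation}\label{slope}
\beta(n,d,k)=1+nk\,(d/n-\mu_1).
\end{equation}
Note also that $\beta(n,d,k)=0$ forces $m=1$, $g$ exceptional and $d=d_0$.

\begin{proposition}\label{bound}
For a balanced map, $\mu(E)\ge\mu_*$. If $g$ is exceptional, $m>1$ and $\mu(E)=\mu_*$, then $E$ is not stable.
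\end{proposition}
\begin{proof}
We use induction on $k$, keeping $x$ fixed. Suppose that there is a non-zero proper tight subspace $V_1$. Then $V_1$ and $V/V_1$ are mixed, so they define balanced maps with the same ratio $x$. Their quotient bundles are the image $E_1$ of $V_1$ in $E$, and the quotient of $E$ by the saturation of $E_1$. Both have slope $\ge\mu_*$ by induction, and both assertions follow.

Now let $f$ be irreducible. Proposition \ref{list}, Theorem \ref{pet} and \eqref{chi} give
$$\mu(E)\ge(1-x)\Bigl(g-1+\frac{\dim S}{\dim Y}\Bigr).$$
In case (a), this says that $\beta\ge0$. So $\mu(E)\ge\mu_*$, and $\mu(E)\ge\mu_1$ if $m>1$.

In cases (b), (d) and (e), we have $x(1-x)\dim S\ge\dim Y$, and hence $\mu(E)\ge\mu_1$. For (b), this holds because $2(\ell-2)(\ell+1)\ge\ell^2$ when $\ell\ge4$.

In case (c), we obtain $\mu(E)\ge\mu_1-\frac1{n+1}$, where $\mu_1=\frac{g+3}2$. If $g$ is odd, then $\mu_1$ and $n\mu(E)$ are integers, so $\mu(E)\ge\mu_1$. If $g$ is even, it is exceptional and $\mu_*=\mu_1-\frac12<\mu(E)$.
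\end{proof}

\begin{corollary}\label{nec}
If $\widetilde B(n,d,k)\ne\emptyset$, then $d/n\ge\mu_*$. If $g$ is exceptional and $m>1$, then $B(n,md_0,k)=\emptyset$.
\end{corollary}
\begin{proof}
Let $E$ be semistable of slope $\le\mu_*$, with $V\subset H^0(E)$. By Propositions \ref{bal} and \ref{bound}, the subsheaf generated by $V$ has rank $n$ and slope $\ge\mu_*$. It therefore equals $E$, and Proposition \ref{bound} applies to $E$.
\end{proof}

\section{Existence}\label{exist}
Put $N=\dim X=n(k-n)$. We call a map $f$ from a smooth curve to $X$ {\em good} if $H^1(f^*T_X)=0$, the bundle $E$ is stable, and $V\to H^0(E)$ is injective. This is an open condition. The following smoothing argument is standard (compare \cite{T1}).

\begin{lemma}\label{smooth}
Let $f$ be a map to $X$ from a connected nodal curve with smooth components $C_i$, with $H^1(f^*T_X)=0$. Suppose that $E$ is semistable on every component and that $f$ is good on one of them. Then $f$ deforms to a good map from a general curve.
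\end{lemma}
\begin{proof}
Since $H^1(f^*T_X)=0$, the map extends over a versal deformation of the curve. Only stability needs proof. A subbundle of rank $0<r<n$ on a smoothing has a flat limit $G\subset E$. Let $G_i$ be the saturation of its image in $E|_{C_i}$. If there are $\delta$ nodes, then
$$\chi(G)\le\sum\chi(G_i)-r\delta<\frac rn\Bigl(\sum\chi(E|_{C_i})-n\delta\Bigr)=\frac rn\chi(E).\qedhere$$
\end{proof}

We shall glue two curves at many points. To control cohomology, we need to prescribe the values at these points both of $f$ and of sections of $f^*T_X$. Let $\mathbf X_b$ be the total space of $T_X^{\oplus b}$.

\begin{lemma}\label{interp}
Fix $b$ and $j$. Let $f$ be good and full, and let $v_1,\dots,v_b\in H^0(f^*T_X)$ be linearly independent modulo $\fsl(V)$. Then $\mathbf f=(f,v_1,\dots,v_b):C\to\mathbf X_b$ can be deformed, together with $C$, so as to pass through $j$ general points of $\mathbf X_b$, with $f$ remaining good.
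\end{lemma}
\begin{proof}
Let $R=\CC\oplus\CC^b$, with $\CC^b$ an ideal of square zero. Then $\mathbf X_b$ is the variety of free $R$-module quotients of $V\otimes R$ of rank $n$. Thus $\mathbf f$ is a map to a Grassmannian of quotients of $V\otimes R$. It is balanced, since its subbundle and quotient bundle are extensions of copies of $M$ and $E$ respectively. Likewise $\mathbf T=\mathbf f^*T_{\mathbf X_b}$ is an extension of copies of $f^*T_X$. So $\mathbf T$ is pure of weight $1$ and $H^1(\mathbf T)=0$.

Let $\fa$ be the Lie algebra of $\mathbf f$ given by Proposition \ref{alg}. By part (iv), $\fa\subset\End V\otimes R$. Let $\fa'$ be its projection, modulo the centre, to $\fsl(V)\otimes R$. By Lemma \ref{full}, $\fa'$ surjects onto $\fsl(V)$. The kernel is a submodule of $\fsl(V)\otimes\CC^b$, so it equals $\fsl(V)\otimes B$ for some $B\subset\CC^b$.

Suppose that $B\ne\CC^b$, and choose a surjection $R\to\CC[\epsilon]$ killing $B$. It corresponds to a non-trivial linear combination $v$ of the $v_i$. The image of $\fa'$ in $\fsl(V)[\epsilon]$ is the graph of a derivation. So it is the conjugate of $\fsl(V)$ by $1+\epsilon\xi$ for some $\xi\in\fsl(V)$. By Proposition \ref{alg}(ii), it contains a grading element for $(f,v)$ at each general point of $C$. Hence the subbundle of $V[\epsilon]\otimes\cO$ defined by $(f,v)$ is $(1+\epsilon\xi)M[\epsilon]$. This says that $v$ is induced by $\xi$, a contradiction.

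So $B=\CC^b$ and $\gr_1\fa=\mathbf T$. By Proposition \ref{alg}(iii), along no subsequence does a proper tight subbundle of $\mathbf T$ contain $T_C$. The torsion-free quotient $\mathbf N$ of $\mathbf T/T_C$ therefore has $\mu_{\min}(\mathbf N)\ge(1+\varepsilon)g$ for some $\varepsilon>0$. Apply Corollary \ref{RR}(ii) successively to $\mathbf N(-p_1-\dots-p_i)$. It shows that $H^0(\mathbf T/T_C)$ surjects onto the sum of the fibres at $j$ general points. Since deformations of $(C,\mathbf f)$ are unobstructed, evaluation at $j$ moving points is submersive.
\end{proof}

\begin{proposition}\label{suff}
If $\beta(n,d,k)\ge0$, then $B(n,d,k)\ne\emptyset$.
\end{proposition}
\begin{proof}
Tensoring by $\cO(p)$ increases $d$ by $n$, so we may assume that $\beta:=\beta(n,d,k)<nk$.

We first construct good full maps with bounded Brill-Noether number. Choose $D$ such that each of the following proper subvarieties of $X$ lies in a hypersurface section of degree $D$:
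\begin{itemize}
\item the translates of the varieties (b)--(e) of Proposition \ref{list};
\item the loci where a subspace $0\ne V_1\ne V$ has image of dimension at most $x\dim V_1$.
\end{itemize}
Let $C_0$ have genus $2$. A stable bundle $E_0$ of rank $n$ and degree $e\gg0$, with $k$ general sections, gives a good map $f_0$, because $f_0^*T_X$ is a quotient of $V^*\otimes E_0$. For the same reason, $H^1(f_0^*T_X(-\Delta))=0$ for divisors $\Delta$ of any given degree once $e$ is large. So, for all $e$ at least some $e_0$, we may assume that $f_0$ passes through $\max\{k+1,h^0(\cO_X(D))\}$ general points of $X$.

The bundle of $(n-1)$-jets of $\cO_{\PP^1}(k-1)$ gives a rational curve of degree $N$ in $X$ with
$$E\cong\cO(k-n)^{\oplus n},\qquad M\cong\cO(-n)^{\oplus(k-n)},\qquad T_X|_{\PP^1}\cong\cO(k)^{\oplus N}.$$
Its deformations with the same splitting types pass through $k+1$ general points. Attach $r$ such curves to $C_0$, each along its own set of $k+1$ general points of $C_0$. As $\cO(-1)^{\oplus N}$ has no cohomology, Lemma \ref{smooth} applies. It gives good maps of degree $e+Nr$ from generic curves of genus $2+kr$, with images in no hypersurface section of degree $D$. Their Brill-Noether number depends only on $e$. For bounded $e$ and $r\to\infty$, they are balanced by Proposition \ref{bal}. By the choice of $D$ and Proposition \ref{list}, they are full.

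Now choose $j\equiv g-3\pmod k$, large but bounded independently of $g$. Write $g-j-3=k(r_1+r_2)$ with $r_1,r_2\to\infty$. The integer $e=d-N(r_1+r_2)$ satisfies
$$ke=\beta+k^2-1+N(j+2).$$
So we can write $e=e_1+e_2$ with $e_i\ge e_0$ bounded. Let $f_i:C_i\to X$ be the map constructed from $(e_i,r_i)$. By Theorem \ref{pet} and its proof, $\fsl(V)$ injects into $H^0(f_i^*T_X)$; let $b_i$ be its codimension.

Take general points $y_1,\dots,y_j\in X$ and put $\Sigma=\bigoplus T_{y_l}X$. Since $j$ is large, $\fsl(V)$ injects into $\Sigma$. By Lemma \ref{interp}, we can deform each $f_i$ to a good map through $y_1,\dots,y_j$ in such a way that the image of $H^0(f_i^*T_X)$ in $\Sigma$ contains $b_i$ prescribed general vectors.

Glue $C_1$ and $C_2$ at these $j$ points. The union has genus $g$ and carries a map $f$ of degree $d$. Computing $\chi(f^*T_X)$ by \eqref{chi}, we find
$$(k^2-1)+b_1+b_2=jN+\beta\ge\dim\Sigma.$$
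So $\fsl(V)$ and the $b_1+b_2$ general vectors span $\Sigma$. Hence $H^1(f^*T_X)=0$, and Lemma \ref{smooth} completes the proof.
\end{proof}

\begin{proposition}\label{excep}
Let $g$ be exceptional. Then $\widetilde B(n,md_0,k)\ne\emptyset$, and $B(n,d,k)\ne\emptyset$ for all $d>md_0$.
\end{proposition}
\begin{proof}
By Proposition \ref{suff}, $B_0=B(n_0,d_0,k_0)$ is non-empty, and direct sums give the first assertion. For the second, we may assume $\beta(n,d,k)<0$, so that $t=d-md_0$ is bounded.

We claim that $B_0$ has at least $m$ points. If it has a finite number $\nu$ of points, the product of their determinants is a rational section of the relative Picard variety of degree $\nu d_0$ over $\mathcal M_g$. Every such section is a power of $K$ \cite{Mes}, so $g-1$ divides $\nu d_0$. By \eqref{beta}, $g-1$ then divides $\nu(k_0^2-1)$. So $\nu\to\infty$.

Choose distinct $E_1,\dots,E_m\in B_0$ and subspaces $V_i\subset H^0(E_i)$ of dimension $k_0$. As in Corollary \ref{nec}, $V_i$ generates $E_i$ and gives a balanced map. This map is irreducible since $\gcd(n_0,k_0)=1$. It falls under case (a) of Proposition \ref{list}, since the other cases have $\beta\ge1$ or non-coprime type. So it is full.

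Let $\fa$ be the Lie algebra of the balanced map $\bigoplus V_i\to E=\bigoplus E_i$. By Proposition \ref{alg}(iv) and Lemma \ref{full}, $\fa\subset\bigoplus\End V_i$ and each projection contains $\fsl(V_i)$. By Goursat's lemma, $\fa\supset\bigoplus\fsl(V_i)$, unless its image modulo scalars in some pair of factors is the graph of an isomorphism $\fsl(V_i)\to\fsl(V_l)$.

Such an isomorphism matches grading elements at general points. If it comes from $V_i\cong V_l$, then $E_i\cong E_l$, which is false. If it comes from $V_i\cong V_l^*$, then $x=\frac12$ and $k_0=2$, so it is also of the first kind. Thus $\fa\supset\bigoplus\fsl(V_i)$. By Proposition \ref{alg}(ii), every tight subbundle of $E$ is a sum of some of the $E_i$.

Let $\widehat E\supset E$ be obtained by elementary transformations of length $1$ at $t$ distinct points, along lines having non-zero component in every $E_i$. Suppose that a non-zero proper subbundle $\widehat G$ has slope $\ge\mu(\widehat E)$. Then $G=\widehat G\cap E$ has slope $\ge\mu(E)-t$, so it is tight and is a proper partial sum. None of the chosen lines lies in $G$, so $\widehat G=G$. But $\mu(G)=\mu(E)<\mu(\widehat E)$. Hence $\widehat E\in B(n,d,k)$.
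\end{proof}

\section{The main theorem and examples}\label{final}
\begin{theorem}\label{main}
Fix $k>n\ge1$. There exists $g_0$ such that the following hold on a general curve of any genus $g\ge g_0$, for all $d$.
\begin{itemize}
\item[(i)] $B(n,d,k)\ne\emptyset$ if and only if either $\beta(n,d,k)\ge0$, or $g$ is exceptional and $d>md_0$.
\item[(ii)] $\widetilde B(n,d,k)\ne\emptyset$ if and only if either $\beta(n,d,k)\ge0$, or $g$ is exceptional and $d\ge md_0$.
\end{itemize}
\end{theorem}
\begin{proof}
By \eqref{slope}, the condition in (ii) is $d/n\ge\mu_*$. The condition in (i) differs from it only by excluding $d=md_0$ when $g$ is exceptional and $m>1$. A sequence of counter-examples with $g\to\infty$ would therefore contradict Corollary \ref{nec}, Proposition \ref{suff} or Proposition \ref{excep}.
\end{proof}

\begin{corollary}\label{cor2}
Fix $k>n$ with $k\ge m^2$. On a general curve of large genus, $B(n,d,k)\ne\emptyset$ if and only if $\beta(n,d,k)\ge0$. In particular, for each $k\ge3$ and all large $g$,
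$$B(2,d,k)\ne\emptyset\Longleftrightarrow d\ge k+\frac{2(k-2)(g-1)-1}{k}.$$
\end{corollary}
\begin{proof}
For exceptional $g$, \eqref{slope} reads $\beta(n,d,k)=1+k(d-md_0)-m^2$. This is positive when $d>md_0$.
\end{proof}

\begin{corollary}\label{corunif}
Fix $n$ and $\varepsilon>0$. On a general curve of large genus, the conclusions of Theorem \ref{main} hold simultaneously for all $k>n$ and all $d\le(1-\varepsilon)ng$.
\end{corollary}
\begin{proof}
Choose $k_1>\max\{n,n/\varepsilon\}$ and apply the theorem to the finitely many $k\le k_1$. For $k\ge k_1$, we have $\mu_*\ge(1-n/k_1)(g-1)>d/n$. So the numerical conditions fail, and $\widetilde B(n,d,k)\subset\widetilde B(n,d,k_1)=\emptyset$.
\end{proof}

\begin{example}
For $(n,k)=(2,4)$, Corollary \ref{cor2} gives the condition $d\ge g+3$, as found for $g=10$ in \cite{GMN}. For odd $g$, the locus $B(2,g+3,4)$ has a component of dimension $2$, although $\beta=1$ (\cite{FO}, \cite[section 7]{GMN}). Its members map $C$ to a quadric threefold, which is $LG(2,4)$. Thus case (c) of Proposition \ref{list} cannot be omitted.
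\end{example}

\begin{example}
For $(n,k)=(3,6)$, the exceptional genera are the even ones. The only non-empty stable locus with $\beta<0$ in large genus is $B(3,\frac{3g}2+4,6)$, for which $\beta=-2$; this is one of the examples of \cite{Me}. For $(n,k)=(12,30)$, the genus is exceptional when $g\equiv2\pmod5$. Here $B(12,\frac{36(g+3)}5+1,30)$ is non-empty with $\beta=-5$, and its members constructed above are built from bundles of rank $2$ with $5$ sections.
\end{example}

\begin{remark}\label{limits}
Some restriction on the slope is needed in Corollary \ref{corunif}. For $r\ge3$, a general curve of genus $r^2$ carries stable bundles of rank $2$ with canonical determinant and $2r$ sections \cite{T2}; these have $\beta=-3$ and $d=md_0$. Bundles with canonical determinant have recently been used to study the birational geometry of $\mathcal M_{16}$ and $\mathcal M_{19}$ \cite{FV,F}. Our method requires $k$ to be bounded and does not reach them.
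\end{remark}

\end{document}
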